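\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Singular Sets for the Special Lagrangian Equation]{A Dimension Bound for the Singular Set of Semiconvex Solutions to the Special Lagrangian Equation}
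\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semiconvex viscosity solutions of the special Lagrangian equation are known to be analytic outside a closed set of Lebesgue measure zero. Mooney and Savin showed that they need not be $C^{1}$ and that their gradient graphs need not be minimal. We prove that the singular set has Hausdorff dimension at most $n-\kappa$, where $\kappa>0$ depends only on $n$ and the semiconvexity constant. This holds in every dimension and for every phase, with no upper bound or integrability assumption on the Hessian. The proof also covers the Lagrangian mean curvature equation with H\"older continuous phase and the special Lagrangian curvature equation.
\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}
Let $\Omega$ be an open subset of $\RR^{n}$ and let $\Theta\in(-n\pi/2,n\pi/2)$ be a constant, called the phase. The special Lagrangian equation of Harvey and Lawson \cite{hl} is
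\begin{equation}
\label{sle}
\tr\arctan D^{2}u=\sum_{i=1}^{n}\arctan\lambda_{i}(D^{2}u)=\Theta\quad\text{in }\Omega.
\end{equation}
The gradient graph of a smooth solution is volume-minimizing. A continuous function $u$ is a viscosity solution if $\tr\arctan D^{2}\phi(x)\geq\Theta$ whenever $\phi\in C^{2}$ touches $u$ from above at $x$, and the opposite inequality holds whenever $\phi$ touches $u$ from below. Given $K\geq1$, we call $u$ \emph{$K$-semiconvex} if $u+\frac{K}{2}|x|^{2}$ is convex on every ball in $\Omega$, and we then write $\partial u$ for its subdifferential. We put
\[
\reg u=\{x\in\Omega\ |\ u\text{ is }C^{2}\text{ near }x\},\qquad \sing u=\Omega\setminus\reg u.
\]
The set $\sing u$ is relatively closed, and a solution of \eqref{sle} is real analytic on $\reg u$ by classical elliptic theory. We prove the following bound.

\begin{thm}
\label{main}
There is $\kappa=\kappa(n,K)>0$ such that every $K$-semiconvex viscosity solution $u$ of \eqref{sle} satisfies
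\[
\cH^{n-\kappa}(\sing u)=0.
\]
\end{thm}

To put this in context, recall that $\sing u$ is empty when $|\Theta|\geq(n-2)\pi/2$, by the estimates of Wang and Yuan \cite{wy2}, and when $u$ is convex, by the work of Chen, Shankar and Yuan \cite{csy}. For $|\Theta|<(n-2)\pi/2$, singular solutions of class $C^{1,\alpha}$ were found by Nadirashvili and Vl\u{a}du\c{t} \cite{nv} and by Wang and Yuan \cite{wy1}. Mooney and Savin \cite{ms} constructed a solution whose gradient jumps across a hypersurface and whose gradient graph is not minimal. Mooney and Shankar \cite{msh} extended this example to all such phases, and found the sharp amount of semiconvexity that forces smoothness. All of these singular solutions are semiconvex, up to a change of sign. In the positive direction, Savin's small perturbation theorem has the following consequence.

\begin{thm}[\cite{savin}]
\label{savin}
If a viscosity solution $u$ of \eqref{sle} has a second order Taylor expansion at $x$, then $x\in\reg u$.
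\end{thm}

Together with Alexandrov's theorem this gives $\cH^{n}(\sing u)=0$ for semiconvex solutions; see \cite[Proposition 3.1]{fan2}. To our knowledge no better bound was available for this class. More is known under extra hypotheses. If $u\in C^{1,1}$, the equation is uniformly elliptic and the dimension estimate of Armstrong, Silvestre and Smart \cite{ass} applies; sharp results in this case are due to Bhattacharya, Orriols and Skorobogatova \cite{bos}. Fan \cite{fan2} proved that the gradient graph of a semiconvex solution is volume-minimizing when $u\in W^{2,p}$ for a suitable $p$ depending on $n$ and $\Theta$. Both hypotheses exclude the examples of \cite{ms,msh}. The bound $\cH^{n-1}(\sing u)=0$ is known for convex solutions of the Monge--Amp\`ere equation \cite{mooney} and of the Hessian equations \cite{hu}. Those equations are concave, which \eqref{sle} is not in the range where singularities occur.

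Theorem \ref{main} is a special case of a result for equations of the form
\begin{equation}
\label{general}
\tr\arctan\big(G\,D^{2}u\,G\big)=\psi,\qquad G=G(x,u,Du),\quad\psi=\psi(x,u,Du),
\end{equation}
where $G$ takes values in the positive definite symmetric matrices. For $G=I$ this is the Lagrangian mean curvature type equation, which includes the self-similar solutions of Lagrangian mean curvature flow. It can have singular solutions that are convex \cite{bs}.

\begin{thm}
\label{variable}
For $\gamma\in(0,1]$ there is $\kappa=\kappa(n,K,\gamma)>0$ with the following property. Let $G$ and $\psi$ be locally $C^{0,\gamma}$ on $\Omega\times\RR\times\RR^{n}$, and let $u$ be a $K$-semiconvex viscosity solution of \eqref{general} such that
\[
K^{-1}I\leq G(x,u(x),p)\leq KI\quad\text{for all }x\in\Omega,\ p\in\partial u(x).
\]
Then $\cH^{n-\kappa}(\sing u)=0$.
\end{thm}

The obstacle to a dimension estimate is that the smallness required in Savin's theorem depends on the size of the Hessian. We remove this dependence by proving an $\ep$-regularity theorem whose hypotheses are stated on an ellipsoid of arbitrary eccentricity. We work with the Legendre transform $v$ of $u+\frac{K+1}{2}|x|^{2}$, which amounts to the rotation used in \cite{yuan,csy}. As in \cite{ms}, the function $v$ satisfies a uniformly elliptic equation where $D^{2}v>0$, and only an inequality elsewhere. We therefore arrange that $v$ is always touched from below by strictly convex functions. These are built from translates and heat extensions of $v$, and $v$ itself takes the place of a cutoff function.

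The hypotheses of the $\ep$-regularity theorem are then verified by a quantitative form of Alexandrov's theorem, in which no equation appears. We write $M[\xi]=M\xi\cdot\xi$ for a symmetric matrix $M$.

\begin{thm}
\label{alexandrov}
For $\ep\in(0,1/2)$ there is $L=L(n,\ep)\geq1$, and for each $\delta>0$ there is $\kappa=\kappa(n,\ep,\delta)>0$, with the following property. Suppose that $U-\frac12|x|^{2}$ is convex on a ball $B\subset\RR^{n}$. Then for $\cH^{n-\kappa}$-almost every $x_{0}\in B$, the function $U$ is differentiable at $x_{0}$, and there are arbitrarily small $h>0$ for which one can find an invertible matrix $T$ with $x_{0}+T\overline{B}_{1}\subset B$ and a symmetric matrix $M$ with $L^{-1}I\leq M\leq LI$ such that
\begin{equation}
\label{uhat}
\hat U(\xi)=h^{-1}\big(U(x_{0}+T\xi)-U(x_{0})-DU(x_{0})\cdot T\xi\big)
\end{equation}
satisfies
\begin{equation}
\label{goodsection}
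L^{-1}|\xi|^{2+\ep}\leq\hat U(\xi)\leq L|\xi|^{2-\ep},\qquad\big|\hat U(\xi)-\tfrac12M[\xi]\big|\leq\delta\qquad\text{for }|\xi|\leq1.
\end{equation}
\end{thm}

It is essential for us that $L$ does not depend on $\delta$. Using a compact, scale-invariant class to turn a statement about null sets into a dimension bound is a known device; see \cite{cheng} for the case of harmonic maps. Here the class has to be invariant under all affine changes of variables, as in Caffarelli's theory of the Monge--Amp\`ere equation \cite{caf}.

The number $\kappa$ that we obtain is not explicit. It cannot exceed $\gamma$ in Theorem \ref{variable} (Remark \ref{cantor}), so no bound below $n$ holds for all H\"older continuous phases at once. For constant phase the examples of \cite{ms,msh} have singular sets of dimension $n-1$. We do not know whether this is the largest possible value, and we do not treat solutions whose Hessian has no one-sided bound.

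Our last result concerns the special Lagrangian curvature equation introduced by Smith \cite{smith}. Qiu and Tao \cite{qt} recently showed that it has Lipschitz viscosity solutions which are not $C^{1}$, already for $n=2$.

\begin{coro}
\label{curvature}
Let $u$ be $K$-semiconvex with $|Du|\leq K$ almost everywhere, and suppose that the principal curvatures $k_{1},\dots,k_{n}$ of its graph satisfy $\sum_{i}\arctan k_{i}=\Theta$ in the viscosity sense. Then $u$ is real analytic outside a relatively closed set of zero $\cH^{n-\kappa}$-measure, where $\kappa=\kappa(n,K)>0$.
\end{coro}

Section 2 derives the conditions satisfied by the Legendre transform. Section 3 contains an improvement of flatness, which is iterated in Section 4 to give the $\ep$-regularity theorem. Theorem \ref{alexandrov} is proved in Section 5, and Theorems \ref{main} and \ref{variable} in Section 6. Section 7 treats Corollary \ref{curvature}. Throughout, $|M|$ is the operator norm of a matrix, and a quadratic polynomial is one of degree at most two.

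\section{The Legendre transform and the class $\cF_{\Lambda}$}
This section reduces \eqref{general} to a problem for convex functions with bounded Hessian. Let $\cK$ be the set of symmetric matrices $N$ with $0\leq N\leq I$. Let $\cV$ be the set of convex functions $v\in C^{1,1}_{\mathrm{loc}}(\RR^{n})$ with $D^{2}v\in\cK$ almost everywhere. For $\Lambda\geq1$, let $\cF_{\Lambda}$ be the class of $C^{2}$ functions $H:\cK\to\RR$ with
\[
\Lambda^{-1}I\leq DH\leq\Lambda I,\qquad|D^{2}H|\leq\Lambda.
\]
If $H\in\cF_{\Lambda}$ and $N,N'\in\cK$ satisfy $N-N'=M+Z$ with $M\geq0$, then integrating along the segment from $N'$ to $N$ gives
\begin{equation}
\label{ellipticity}
H(N)-H(N')\geq\Lambda^{-1}|M|-n\Lambda|Z|.
\end{equation}

\begin{defi}
Let $H\in\cF_{\Lambda}$ and $\eta\geq0$. A function $v\in\cV$ is an \textbf{$\eta$-solution} for $H$ in an open set $S$ if at almost every point of $S$ we have
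\[
H(D^{2}v)\geq-\eta,\qquad\text{and}\qquad H(D^{2}v)\leq\eta\ \text{ if }D^{2}v>0.
\]
\end{defi}

Now let $u$ be as in Theorem \ref{variable}, fix an open ball $B\subset\subset\Omega$, and put $k=K+1$. Define
\begin{equation}
\label{legendre}
U(x)=u(x)+\tfrac{k}{2}|x|^{2},\qquad v(y)=\max_{x\in\overline B}\big(x\cdot y-U(x)\big).
\end{equation}
Since $U-\frac12|x|^{2}$ is convex, we have $v\in\cV$, and the maximum is attained only at $x=Dv(y)$. The set $Y=\{y\ |\ Dv(y)\in B\}=\partial U(B)$ is open and bounded. For constant coefficients the next lemma is essentially contained in \cite{csy,msh,fan2}.

\begin{lemm}
\label{equation}
There are $\Lambda=\Lambda(n,K)$, a constant $C_{u}$, and operators $H_{y}\in\cF_{\Lambda}$ for $y\in Y$, such that
\begin{equation}
\label{holder}
|H_{y}(N)-H_{y'}(N)|\leq C_{u}|y-y'|^{\gamma}\quad\text{for }y,y'\in Y,\ N\in\cK,
\end{equation}
and such that for almost every $y\in Y$ we have $H_{y}(D^{2}v(y))\geq0$, with equality if $D^{2}v(y)>0$.
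\end{lemm}

\begin{proof}
For positive definite $N$ and $G$ let
\[
F(N,G)=-\tr\arctan\big(G(N^{-1}-kI)G\big)=-\tr\arctan(\tilde N^{-1}-E),
\]
where $\tilde N=G^{-1}NG^{-1}$ and $E=kG^{2}$. The gradient of $\tr\arctan M$ is $(I+M^{2})^{-1}$, so the gradient of $F$ with respect to $\tilde N$ is
\[
\big(\tilde N^{2}+(I-\tilde NE)(I-E\tilde N)\big)^{-1}.
\]
The matrix being inverted has quadratic form $|\tilde N\xi|^{2}+|\xi-E\tilde N\xi|^{2}$, which is positive definite for every symmetric $\tilde N$. Integrating along segments from $N=I$, we extend $F$ to a real analytic function of $(N,G)$, defined for all symmetric $N$, with $D_{N}F>0$. By compactness there is $\Lambda(n,K)$ such that $F(\cdot,G)\in\cF_{\Lambda}$ whenever $K^{-1}I\leq G\leq KI$.

For $y\in Y$ let $x=Dv(y)$, so that $y-kx\in\partial u(x)$. Set $H_{y}(N)=F(N,G)+\psi$, with $G$ and $\psi$ evaluated at $(x,u(x),y-kx)$. This point depends on $y$ in a Lipschitz way and stays in a compact subset of $\Omega\times\RR\times\RR^{n}$, which gives \eqref{holder}.

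Suppose that $v$ has a second order expansion at $y\in Y$ with Hessian $N$. Recall that $U(x')=\sup_{y'}(x'\cdot y'-v(y'))$ for $x'\in B$. For $s>0$, the choice $y'=y+(N+sI)^{-1}(x'-x)$ shows that
\[
U(x')\geq U(x)+y\cdot(x'-x)+\tfrac12(N+sI)^{-1}[x'-x]\quad\text{for }x'\text{ near }x.
\]
Since $u$ is a supersolution, $H_{y}(N+sI)\geq0$. Suppose in addition that $N>sI$. In a small ball about $y$, the function $v$ lies above its tangent plane plus $\frac12(N-sI)[y'-y]$. For $x'$ near $x$ the supremum is attained in this ball, by concavity. Hence
\[
U(x')\leq U(x)+y\cdot(x'-x)+\tfrac12(N-sI)^{-1}[x'-x]\quad\text{for }x'\text{ near }x,
\]
and $H_{y}(N-sI)\leq0$ because $u$ is a subsolution. It remains to let $s\to0$.
\end{proof}

We will use the maximum principle in the following form. It is Jensen's lemma applied to $\Phi-|z-z_{0}|^{4}$, combined with the almost everywhere twice differentiability of $\Phi$.

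\begin{lemm}[\cite{cil}, Lemma A.3]
\label{jensen}
Let $\Phi$ be $C^{1,1}$ near a local maximum point $z_{0}\in\RR^{m}$, and let a null set of $\RR^{m}$ be given. Then there are points $z_{j}\to z_{0}$ outside this set at which $\Phi$ has a second order expansion with $D^{2}\Phi(z_{j})\leq I/j$.
\end{lemm}

\section{Improvement of flatness along a section}
We now show that an approximate solution is very close to a smooth function, provided that it is flat at unit scale everywhere in a large sublevel set. This set may be arbitrarily elongated. Constants $C$ in this section depend only on $n$ and $\Lambda$.

\begin{prop}
\label{improvement}
There is $\omega_{0}=\omega_{0}(n,\Lambda)>0$ such that the following holds for $0<\omega\leq\omega_{0}$. Let $v\in\cV$ satisfy $v\geq v(0)=0$. Suppose that $S=\{v<\omega^{-3}\}$ is bounded and that $v$ is an $\omega^{2}$-solution for some $H\in\cF_{\Lambda}$ in $S$. Let $A\in\cK$, put $w(y)=v(y)-\frac12A[y]$, and suppose that for each $y\in S$ there is an affine function $\ell_{y}$ with
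\begin{equation}
\label{flat}
|w(z)-\ell_{y}(z)|\leq\omega(1+|z-y|)^{3}\quad\text{for all }z\in\RR^{n}.
\end{equation}
Then there is a quadratic polynomial $P$ such that
\[
|v(y)-P(y)|\leq C\omega\big(|y|^{3}+\omega^{1/13}\big)\quad\text{for }y\in B_{1}.
\]
\end{prop}

\begin{proof}
Put $\lambda=\omega^{1/13}$. For a function $f$ of polynomial growth, let $f_{t}$ be its convolution with the Gaussian kernel of the equation $\partial_{t}f=\tr(DH(A)D^{2}f)$. Then
\begin{equation}
\label{heatglobal}
A+D^{2}w_{t}=D^{2}v_{t}\in\cK,\qquad|w_{t}-w|\leq C\qquad\text{in }\RR^{n},\text{ for }0<t\leq2.
\end{equation}
Let $g=w-w_{1}$. The convolution preserves affine functions, so \eqref{flat} implies that for $y\in S$, $e\in\RR^{n}$ and $0<t\leq2$,
\begin{equation}
\label{heatlocal}
|D^{2}w_{t}(y)|\leq\frac{C\omega}{t},\qquad|D^{3}w_{1}(y)|\leq C\omega,\qquad|g(y+e)|\leq C\omega(1+|e|)^{3}.
\end{equation}

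Since $S$ is bounded, $v$ grows at least linearly. We can therefore fix $s>0$ so small that the function
\[
\chi(y)=\omega^{2}(1+v(y))-s\sqrt{1+|y|^{2}}
\]
satisfies $\frac12\omega^{2}(1+v)\leq\chi\leq\omega^{2}(1+v)$. Its Hessian is
\begin{equation}
\label{penalty}
D^{2}\chi=\omega^{2}D^{2}v-Q(y),\quad\text{where }Q\text{ is continuous and }0<Q\leq\omega^{2}I.
\end{equation}
From $v\geq0$ and $D^{2}v\leq I$ we get $|Dv|^{2}\leq2v$, and hence $v(y+e)\leq2v(y)+|e|^{2}$. It follows that $\chi(y+e)\leq4\chi(y)$ for $|e|\leq1$, and that
\begin{equation}
\label{inside}
\overline B_{1}(y)\subset S\quad\text{whenever }\chi(y)<\frac{1}{4\omega}.
\end{equation}

\textbf{Step 1: A modulus of continuity for $g$}

We claim that
\begin{equation}
\label{modulus}
g(y+e)-g(y)\leq C\omega\big(\lambda+(|e|/\lambda)^{1/2}\big)+\chi(y)\quad\text{for }y\in\RR^{n},\ |e|\leq\lambda.
\end{equation}
We use the method of Ishii and Lions \cite{il}, with a third point added so that $v(y)$ is compared with a convex function of $y$. For $|e|\leq\lambda$ let
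\[
\Psi(y,e)=(1-\lambda)w(y+e)+\lambda w_{1}(y-\theta e)-w(y),\qquad\theta=\frac{1-\lambda}{\lambda}.
\]
We can write
\begin{align*}
\Psi(y,e)={}&g(y+e)-g(y)-\lambda g(y+e)\\
&+\big((1-\lambda)w_{1}(y+e)+\lambda w_{1}(y-\theta e)-w_{1}(y)\big),
\end{align*}
and by Taylor's formula the last line is at most $\lambda\sup_{B_{1}(y)}|D^{2}w_{1}|$ in absolute value. Thus $|\Psi|\leq C$ everywhere, by \eqref{heatglobal}. By \eqref{heatlocal} there is $C_{0}=C_{0}(n,\Lambda)\geq1$ such that
\begin{equation}
\label{psi}
|\Psi|\leq C_{0}\omega,\qquad|\Psi-g(y+e)+g(y)|\leq C_{0}\lambda\omega\qquad\text{if }\overline B_{1}(y)\subset S.
\end{equation}
Since $|g|\leq C$, inequality \eqref{modulus} is trivial where $\chi\geq1/(4\omega)$, once $\omega_{0}$ is small. So it suffices to show that
\[
\Phi(y,e)=\Psi(y,e)-C_{0}\omega(|e|/\lambda)^{1/2}-\chi(y)\leq C_{0}\lambda\omega\quad\text{on }\RR^{n}\times\overline B_{\lambda}.
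\]

Suppose not, and let $(y,e)$ be a maximum point of $\Phi$. Then $\chi(y)\leq C$, so $\overline B_{1}(y)\subset S$ by \eqref{inside}, and $0<|e|<\lambda$ by \eqref{psi}. Apply Lemma \ref{jensen} to get $(y_{j},e_{j})\to(y,e)$ such that, at both $y_{j}$ and $y_{j}+e_{j}$, the function $v$ has a second order expansion and satisfies the conditions defining an $\omega^{2}$-solution. Along a subsequence, $D^{2}v(y_{j})\to N$ and $D^{2}v(y_{j}+e_{j})\to N'$. Let $Z=D^{2}w_{1}(y-\theta e)$ and $Q=Q(y)$, and let $\Xi$ be the Hessian of $C_{0}\omega(|\cdot|/\lambda)^{1/2}$ at $e$. Then for all $\xi,\zeta\in\RR^{n}$,
\begin{equation}
\label{form}
(1-\lambda)(N'-A)[\xi+\zeta]+\lambda Z[\xi-\theta\zeta]-(N-A)[\xi]-\Xi[\zeta]-(\omega^{2}N-Q)[\xi]\leq0.
\end{equation}
Taking $\zeta=0$ we find
\[
M:=(1+\omega^{2})N-(1-\lambda)N'-\lambda(A+Z)-Q\geq0.
\]
Since $N'\geq0$, $A+Z\geq0$ and $Q>0$, the matrix $N$ is positive definite. Hence so is $D^{2}v(y_{j})$ for large $j$, and we obtain
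\begin{equation}
\label{twoineq}
H(N)\leq\omega^{2},\qquad H(N')\geq-\omega^{2}.
\end{equation}

Let $b=C_{0}\omega\lambda^{-1/2}|e|^{-3/2}$, so that $b\geq\omega\lambda^{-2}$. The matrix $\Xi$ has the eigenvalue $-b/4$ in the direction $e$, and the eigenvalue $b/2$ on $e^{\perp}$. Put $X=(1-\lambda)(N'-A)$. Since $|Z|\leq C\omega$ and $\omega/\lambda\leq\lambda b$, expanding \eqref{form} gives
\[
-M[\xi]+2X\xi\cdot\zeta+X[\zeta]-\Xi[\zeta]\leq C\lambda b\,(|\xi|^{2}+|\zeta|^{2}).
\]
For $\xi=e/|e|$ and $\zeta=-2\xi$ the terms with $X$ cancel, and we get $|M|\geq b/2$ if $\omega_{0}$ is small. The choices $\xi=0$ and $\zeta=-\xi$ give $X\leq CbI$ and $-X\leq M+CbI$ respectively. Therefore $|N'-A|\leq C|M|$. Now
\[
N-N'=M-\lambda(N'-A)+\lambda Z+Q-\omega^{2}N,
\]
so \eqref{ellipticity} and \eqref{twoineq} yield
\[
2\omega^{2}\geq(\Lambda^{-1}-C\lambda)|M|-C\omega.
\]
As $|M|\geq\frac12\omega\lambda^{-2}$, this is impossible for small $\omega_{0}$. This proves \eqref{modulus}.

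Exchanging the roles of $y$ and $y+e$ in \eqref{modulus}, and using \eqref{heatlocal} when $|e|>\lambda$, we arrive at
\[
|g(y+e)-g(y)|\leq C\omega\big(\lambda+(|e|/\lambda)^{1/2}+|e|^{3}\big)+4\chi(y)\quad\text{for }y\in S,\ e\in\RR^{n}.
\]
Average this in $e$ against the Gaussian kernel at time $t_{0}=\lambda^{6}$. Since
\[
w_{t_{0}}-w=(g_{t_{0}}-g)+(w_{1+t_{0}}-w_{1})
\]
and the last term is at most $C\omega t_{0}$ in absolute value on $S$, we get
\begin{equation}
\label{initial}
|w_{t_{0}}-w|\leq C\lambda\omega+4\chi.
\end{equation}
Outside $S$ this also holds, by \eqref{heatglobal} and \eqref{inside}.

\textbf{Step 2: Comparison with the heat flow}

Because $S$ is bounded, $Dv(S)$ contains a neighborhood of the origin. By the area formula, $D^{2}v>0$ on a subset of $S$ of positive measure. Thus $|H|\leq\omega^{2}$ at some point of $\cK$, and so $|H(A)|\leq C$. Define
\[
f(y,t)=w_{t}(y)-w(y)+(t-t_{0})H(A)\quad\text{on }\RR^{n}\times[t_{0},1].
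\]
Then $|f|\leq C$. For $y\in S$, Taylor's formula for $H$ at $A$ and \eqref{heatlocal} give
\begin{equation}
\label{timeder}
|\partial_{t}f-H(D^{2}v_{t})|\leq C|D^{2}w_{t}|^{2}\leq C\omega^{2}\lambda^{-12}=C\lambda\omega.
\end{equation}
Fix a sign, and let $\mu=C_{1}\lambda\omega$ with $C_{1}$ to be chosen. The function $\pm f-\mu t-4\chi$ attains its maximum at some point $(y,t)$. Suppose that this maximum is positive and that $t>t_{0}$. Then $y\in S$ by \eqref{inside}, and $\pm\partial_{t}f(y,t)\geq\mu$. Lemma \ref{jensen}, applied in the space variable, provides a limit $N$ of Hessians of $v$ at points where the conditions defining an $\omega^{2}$-solution hold, such that
\[
\pm(D^{2}v_{t}(y)-N)\leq4(\omega^{2}N-Q(y)).
\]
With the upper sign this forces $N>0$, so $H(N)\leq\omega^{2}$. With the lower sign we use $H(N)\geq-\omega^{2}$. In both cases \eqref{ellipticity} gives $\pm H(D^{2}v_{t}(y))\leq C\omega^{2}$. By \eqref{timeder} we conclude that $\mu\leq C\lambda\omega$, which is false for a suitable $C_{1}=C_{1}(n,\Lambda)$.

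So the maximum is either nonpositive or attained at $t=t_{0}$. By \eqref{initial} it is at most $C\lambda\omega$. Since $\chi\leq2\omega^{2}$ in $B_{1}$, it follows that
\[
|w-w_{1}-(1-t_{0})H(A)|\leq C\lambda\omega\quad\text{in }B_{1}.
\]
Finally $B_{1}\subset S$, so by \eqref{heatlocal} the function $w_{1}$ differs there from its second order Taylor polynomial at the origin by at most $C\omega|y|^{3}$. The proposition follows.
\end{proof}

\section{An $\ep$-regularity theorem on ellipsoids}
Here we iterate Proposition \ref{improvement}. Fix the exponents
\begin{equation}
\label{exponents}
\alpha=\frac{\gamma}{400},\qquad\beta=\frac{\alpha}{50},\qquad\ep=\frac{\beta}{4}.
\end{equation}
Constants $C$ may now depend on $n$, $\Lambda$ and $\gamma$. For $v\in\cV$ define the excess
\[
\cE(y,R)=R^{-2}\inf_{P}\sup_{B_{R}(y)}|v-P|,
\]
where $P$ ranges over the quadratic polynomials. Note that $\cE\leq1/2$ always. We recall a standard fact \cite{campanato}.

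\begin{lemm}
\label{campanato}
Let $R\geq0$, and suppose that $\cE(y,r)\leq r^{\alpha}$ for all positive $r\geq R$. Then there is a quadratic polynomial $P_{y}$ with
\[
|v(z)-P_{y}(z)|\leq C(R+|z-y|)^{2+\alpha}\quad\text{for all }z\in\RR^{n}.
\]
\end{lemm}

\begin{proof}
Best approximating polynomials on $B_{r}(y)$ and $B_{2r}(y)$ differ by at most $Cr^{2+\alpha}$ on $B_{r}(y)$, hence by at most $Cr^{\alpha}(r+|z-y|)^{2}$ at any point $z$. Take $P_{y}$ to be the polynomial for the radius $R$, or the limit along dyadic radii if $R=0$, and sum over doubling radii up to $R+|z-y|$.
\end{proof}

Let $\|\cdot\|$ be any norm on $\RR^{n}$ with $\|y\|\leq|y|$, and put $E_{r}=\{\|y\|<r\}$. No constant below depends on this norm. We consider the following conditions on $v$, where $L\geq1$.
\begin{enumerate}
\item[(A)] We have $v\in\cV$ and $v\geq v(0)=0$. There is $H\in\cF_{\Lambda}$ such that $v$ is an $r^{\gamma}$-solution for $H$ in $E_{r}$, for every $r\in(0,1]$.
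\item[(G$_{R}$)] We have $L^{-1}\|y\|^{2+\ep}\leq v(y)\leq L\|y\|^{2-\ep}$ whenever $R\leq\|y\|\leq1$.
\item[(E$_{R}$)] We have $\cE(y,R)\leq R^{\alpha}$ whenever $\|y\|\leq R^{1-2\alpha}$.
\end{enumerate}
Thus the excess is measured on Euclidean balls, while their centers range over a ball of the norm $\|\cdot\|$.

\begin{lemm}
\label{step}
There is $R_{1}=R_{1}(n,\Lambda,\gamma,L)\in(0,1)$ with the following property. Let $0<R\leq R_{1}$, and assume \textup{(A)}, \textup{(G$_{R}$)}, and \textup{(E$_{r}$)} for all $r\geq R$. Then \textup{(E$_{R^{1+\beta}}$)} holds.
\end{lemm}

\begin{proof}
Put
\[
\sigma=R^{1-2\alpha},\qquad s=R^{1-4\alpha},\qquad\omega=R^{\alpha(1-6\alpha)},
\]
so that $R<\sigma^{1+\beta}<\sigma<s$. We take $R_{1}$ as small as needed. By (G$_{R}$) and convexity,
\begin{equation}
\label{lipschitz}
|Dv(y)\cdot z|\leq CLr^{1-\ep}\|z\|\quad\text{if }\|y\|\leq r\text{ and }R\leq r\leq1/2.
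\end{equation}

\textbf{Step 1: One Hessian serves for all of $E_{\sigma}$}

For $y\in E_{\sigma}$, Lemma \ref{campanato} provides a polynomial $P_{y}$. Its Hessian $A_{y}$ satisfies
\begin{equation}
\label{seconddiff}
|v(y+e)+v(y-e)-2v(y)-A_{y}[e]|\leq C|e|^{2+\alpha}\quad\text{for }|e|\geq R.
\end{equation}
Taking $y=0$ and $|e|=R$, we see that $|A_{0}-A|\leq CR^{\alpha}$ for some $A\in\cK$. Next take $|e|=s$. By \eqref{lipschitz} with $r=2s$, the second differences of $v$ at $y$ and at $0$ differ by at most $CLs^{1-\ep}\sigma$. Since $s^{-1-\ep}\sigma\leq R^{2\alpha-\ep}\leq R^{\alpha}$, we deduce from \eqref{seconddiff} that
\begin{equation}
\label{onehessian}
|A_{y}-A|\leq CLR^{\alpha(1-4\alpha)}\leq\omega\quad\text{for all }y\in E_{\sigma}.
\end{equation}

\textbf{Step 2: Nearby sections lie in $E_{\sigma}$}

Let $\|y_{*}\|\leq(R^{1+\beta})^{1-2\alpha}=\sigma^{1+\beta}$, and let $\ell$ be the tangent affine function of $v$ at $y_{*}$. Since $\ell(0)\leq v(0)=0$, \eqref{lipschitz} gives $\ell(y)\leq CL\sigma^{(1+\beta)(1-\ep)}\|y\|$. By \eqref{exponents},
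\[
(1+\beta)(1-\ep)>1+\ep,\qquad(1-2\alpha)(2+\ep)<2-3\alpha.
\]
The lower bound in (G$_{R}$) therefore shows that
\[
v-\ell\geq\frac{\sigma^{2+\ep}}{2L}>R^{2-3\alpha}\geq R^{2}\omega^{-3}\quad\text{on }\partial E_{\sigma}.
\]
The convex set $\{v-\ell<R^{2}\omega^{-3}\}$ contains $y_{*}$, so it lies in $E_{\sigma}$.

\textbf{Step 3: Rescaling}

Consider $\tilde v(z)=R^{-2}(v-\ell)(y_{*}+Rz)$. By Step 2 the set $\{\tilde v<\omega^{-3}\}$ is bounded, and $\tilde v$ is an $\omega^{2}$-solution in it, because $\sigma^{\gamma}\leq R^{2\alpha}\leq\omega^{2}$. If $z_{1}$ belongs to this set, then Lemma \ref{campanato} and \eqref{onehessian} show that $\tilde v(z)-\frac12A[z]$ differs from an affine function by at most
\[
CR^{\alpha}(1+|z-z_{1}|)^{2+\alpha}+\tfrac12\omega|z-z_{1}|^{2}\leq\omega(1+|z-z_{1}|)^{3}.
\]
So Proposition \ref{improvement} applies to $\tilde v$. We use its conclusion on the ball of radius $R^{\beta}$. By \eqref{exponents} we have $\omega^{1/13}\leq R^{3\beta}$ and $\beta-6\alpha^{2}>\alpha\beta$. Hence
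\[
\cE(y_{*},R^{1+\beta})\leq C\omega R^{\beta}=CR^{\alpha+\beta-6\alpha^{2}}\leq R^{(1+\beta)\alpha}.\qedhere
\]
\end{proof}

\begin{prop}
\label{epsreg}
There is $\delta_{0}=\delta_{0}(n,\Lambda,\gamma,L)>0$ with the following property. Assume \textup{(A)} and \textup{(G$_{0}$)}, and suppose that $|v-P|\leq\delta_{0}$ on $E_{2}$ for some quadratic polynomial $P$. Then $v$ has a second order expansion at the origin with positive definite Hessian.
\end{prop}

\begin{proof}
Take $\delta_{0}=R_{1}^{3(1+\beta)}$. Condition (E$_{R}$) is trivial for $R\geq1$. If $R_{1}^{1+\beta}\leq R\leq1$ and $\|y\|\leq1$, then $B_{R}(y)\subset E_{2}$, and so $\cE(y,R)\leq\delta_{0}R^{-2}\leq R^{\alpha}$. By Lemma \ref{step} and induction on $j\geq1$, (E$_{R}$) holds for all $R\geq R_{1}^{(1+\beta)^{j}}$, hence for all $R>0$. Lemma \ref{campanato} now gives a matrix $A$ with
\[
|v(y)-\tfrac12A[y]|\leq C|y|^{2+\alpha}.
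\]
Since $\ep<\alpha$, the lower bound in (G$_{0}$) shows that $A[y]>0$ for all $y\neq0$.
\end{proof}

To pass from one point to a neighborhood we need Theorem \ref{savin} for equation \eqref{general}. Versions of Savin's theorem with H\"older continuous data are known; see \cite{fan1}. We include a proof, since it follows quickly from Lemma \ref{step}.

\begin{lemm}
\label{open}
Let $u$, $v$ and $Y$ be as in Section 2. If $v$ has a second order expansion at $y_{0}\in Y$ with positive definite Hessian $A$, then $Dv(y_{0})\in\reg u$.
\end{lemm}

\begin{proof}
Choose $\tau\in(0,1]$ with $A\geq\tau I$. For small $r>0$ and $y_{1}\in B_{r}(y_{0})$ put
\[
\hat v(z)=r^{-2}\big(v(y_{1}+rz)-v(y_{1})-rDv(y_{1})\cdot z\big).
\]
As $r\to0$ we have $\hat v\to\frac12A[z]$ uniformly on $B_{2}$, and uniformly in $y_{1}$. For small $r$, Lemma \ref{equation} shows that $\hat v$ satisfies (A) with the Euclidean norm and $H=H_{y_{1}}$.

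Let $\rho\in(0,1)$, and suppose that $|\hat v-\frac12A[z]|\leq\rho^{3}$ on $B_{2}$. Suppose also that $0<R\leq\rho$ and that $\hat v$ satisfies (E$_{R'}$) for all $R'\geq R$. Let $P$ be the polynomial given by Lemma \ref{campanato} at the origin. Comparing it with $\frac12A[z]$ on $B_{\rho}$, we get $|D^{2}P-A|\leq C\rho^{\alpha}$. The function $\hat v-P$ has Hessian bounded by $C$ and is bounded by $CR^{2+\alpha}$ on $B_{R}$. Hence $|P(0)|\leq CR^{2+\alpha}$ and, by interpolation, $|DP(0)|\leq CR^{1+\alpha/2}$. Consequently
\[
\hat v(z)\geq\Big(\frac{\tau}{2}-C\rho^{\alpha/2}\Big)|z|^{2}\geq\frac{\tau}{4}|z|^{2}\quad\text{for }R\leq|z|\leq\rho,
\]
if we fix $\rho$ small in terms of $\tau$. By convexity and the bound $\hat v\leq\frac12|z|^{2}$, condition (G$_{R}$) follows, with $L=4\tau^{-1}\rho^{-2}$.

Take $R_{1}\leq\rho$ as in Lemma \ref{step} for this $L$, and fix $r$ so small that $|\hat v-\frac12A[z]|\leq R_{1}^{3(1+\beta)}$ on $B_{2}$. The induction in the proof of Proposition \ref{epsreg} then goes through, since (G$_{R}$) is available whenever it is needed. For $v$ this means that $\cE(y_{1},R)\leq(R/r)^{\alpha}$ for all $R>0$ and $y_{1}\in B_{r}(y_{0})$. By Campanato's characterization of H\"older spaces \cite{campanato}, $v$ is $C^{2,\alpha}$ near $y_{0}$. As $D^{2}v(y_{0})>0$, the map $Dv$ has a $C^{1}$ local inverse near $Dv(y_{0})$. This inverse takes values in $\partial U$, so $U$ is $C^{2}$ near $Dv(y_{0})$.
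\end{proof}

\section{Sections of convex functions}
This section is devoted to Theorem \ref{alexandrov}, and does not use the previous ones. Constants $C$ and $c_{0}$ depend only on $n$. A convex function $W$ on $B_{4}$ is called \textbf{normalized} if it differs from some affine function by at most $1$ on $B_{4}$. For such $W$ and $z\in B_{2}$, let $m_{W}(z)\in[0,\infty]$ be the infimum of the numbers $m$ for which there is an affine function $\ell$ with
\[
\ell\leq W\leq\ell+m|\cdot-z|^{2}\quad\text{in }B_{3}.
\]
We call $z\in B_{2}$ a \textbf{$t$-point} if there is an affine function $\ell$ with $\ell(z)=W(z)$ and
\[
W\geq\ell+\frac{1}{4t}|\cdot-z|^{2}\quad\text{in }B_{3}.
\]
We begin with two well-known estimates.

\begin{lemm}
\label{weak}
Let $W$ be normalized and $t\geq3$. Then $|\{z\in B_{2}\ |\ m_{W}(z)>t\}|\leq C/t$. Moreover, the subgradients of $W$ at those points of $B_{2}$ which are not $t$-points lie in a set of measure at most $C/t$.
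\end{lemm}

\begin{proof}
We may assume $|W|\leq1$. The measure $\Delta W$ has mass at most $C$ in $B_{3}$. If $\ell$ supports $W$ at $z\in B_{2}$ and $r\leq1$, then $W-\ell$ is nonnegative and subharmonic, so
\[
\sup_{B_{r/2}(z)}(W-\ell)\leq\frac{C}{r^{n}}\int_{B_{r}(z)}(W-\ell)\leq C\int_{0}^{r}s^{1-n}\Delta W(B_{s}(z))\,ds.
\]
Hence $m_{W}(z)\leq C+C\sup_{s\leq1}s^{-n}\Delta W(B_{s}(z))$, and the first assertion follows from the Hardy--Littlewood maximal inequality.

Let $W^{*}(p)=\max_{z\in\overline B_{3}}(p\cdot z-W(z))$. Then $W^{*}/13$ is normalized. So for all $p\in B_{2}$ outside a set of measure $C/t$, the function $W^{*}$ is differentiable at $p$ and
\[
W^{*}(q)\leq W^{*}(p)+DW^{*}(p)\cdot(q-p)+t|q-p|^{2}\quad\text{for }|q-p|\leq1.
\]
All subgradients of $W$ in $B_{2}$ lie in $\overline B_{1}$. If $p\in\partial W(z)$ with $z\in B_{2}$, and $p$ is not exceptional, then $DW^{*}(p)=z$. For $z'\in B_{3}$ we insert $q=p+(z'-z)/(2t)$ in the inequality $W(z')\geq q\cdot z'-W^{*}(q)$, and find that $z$ is a $t$-point.
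\end{proof}

A cube with center $c$ and diameter $\rho$ is called \textbf{$\delta$-flat} for a function $V$ if there is a convex quadratic polynomial $P$ with $|V-P|\leq\delta\rho^{2}$ on $B_{4\rho}(c)$. Dyadic cubes are taken half-open. Compactness makes Alexandrov's theorem uniform in the following sense.

\begin{lemm}
\label{soft}
Given $D\geq1$ and $\delta>0$, there is an integer $J_{1}=J_{1}(n,D,\delta)$ with the following property. For every convex $V$ on $B_{6\sqrt n}$ with $|V|\leq49nD$, there is $j\in\{0,\dots,J_{1}\}$ such that the dyadic subcubes of $[0,1)^{n}$ of side $2^{-j}$ which are not $\delta$-flat for $V$ have total measure at most $1/D$.
\end{lemm}

\begin{proof}
Fix $V$. At a point where $V$ has a second order expansion, all sufficiently small dyadic cubes containing that point are $\delta/2$-flat. By Alexandrov's theorem and dominated convergence, there is $j=j(V)$ for which the conclusion holds with $\delta/2$ in place of $\delta$. The same $j$ works, with $\delta$, for all functions that are uniformly close enough to $V$ on $B_{5\sqrt n}$. The class of admissible $V$ is compact under locally uniform convergence, so finitely many values of $j$ suffice.
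\end{proof}

The main step is to cover $B_{1}$ by ellipsoids on which $W$ can be normalized again. To an invertible matrix $T$ and a number $h>0$ we assign the weight
\[
\mu(T,h)=|\det T|^{1-1/n}h^{1/2}.
\]
It is multiplicative, in the sense that $\mu(TT',hh')=\mu(T,h)\mu(T',h')$. Given $x\in B_{1}$ and $p\in\partial W(x)$, we write $W_{x,p}(\xi)=W(x+\xi)-W(x)-p\cdot\xi$.

\begin{prop}
\label{cover}
There is $C_{*}=C_{*}(n)\geq1$, and for each $\eta\in(0,1)$ there is $L_{1}=L_{1}(n,\eta)$, such that the following holds for every $\delta>0$ and every integer $J\geq J_{0}(n,\eta,\delta)$. For each normalized $W$ there are finitely many triples $(c_{i},T_{i},h_{i})$, each labelled good or bad, and sets $Q_{i}\subset c_{i}+T_{i}B_{1}$ covering $B_{1}$, with these properties.
\begin{enumerate}
\item We have $c_{i}+T_{i}B_{4}\subset B_{2}$, and $h_{i}^{-1}W(c_{i}+T_{i}\xi)$ is normalized. The singular values of $T_{i}$ lie in $[2^{-3J},2^{-J}]$, and $2^{-C_{*}J}\leq h_{i}\leq2^{C_{*}J}$.
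\item The sum of $\mu(T_{i},h_{i})$ over all triples is at most $C_{*}$, and the sum over the bad triples is at most $\eta$.
\item A good triple has $T_{i}=\rho_{i}I$ and $\rho_{i}^{2}\leq h_{i}\leq L_{1}\rho_{i}^{2}$. There is a matrix $M_{i}$ with $L_{1}^{-1}I\leq M_{i}\leq L_{1}I$ such that, for $x\in Q_{i}\cap B_{1}$ and $p\in\partial W(x)$,
\begin{align}
L_{1}^{-1}|\xi|^{2}\leq W_{x,p}(\xi)\leq L_{1}|\xi|^{2}\quad&\text{for }\rho_{i}\leq|\xi|\leq1,\label{blockgrowth}\\
|W_{x,p}(\xi)-\tfrac12M_{i}[\xi]|\leq\delta\rho_{i}^{2}\quad&\text{for }|\xi|\leq\rho_{i}.\label{blockflat}
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
We will choose $D$ large, $\lambda$ small and $t$ large, in this order and depending only on $n$ and $\eta$. After that we choose $\delta'$ small, depending also on $\delta$, and finally $J_{0}$.

For a cube $Q\subset B_{2}$ put $m(Q)=1+\inf_{Q}m_{W}$. There are $z_{Q}\in Q$ and an affine function $\ell_{Q}$ with
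\begin{equation}
\label{above}
0\leq W-\ell_{Q}\leq m(Q)|\cdot-z_{Q}|^{2}\quad\text{in }B_{3}.
\end{equation}
Start with the dyadic cubes that meet $B_{1}$ and have diameter in $(2^{-J-1},2^{-J}]$. Those with $m(Q)>D$ are kept as they are. If $m(Q)\leq D$, we apply Lemma \ref{soft} to the quadratic rescaling of $W-\ell_{Q}$ that takes $Q$ to $[0,1)^{n}$. This subdivides $Q$ so that the subcubes which are not $\delta'$-flat for $W$ have total measure at most $|Q|/D$.

For large $J$ we obtain disjoint cubes covering $B_{1}$, with diameters in $[2^{-2J},2^{-J}]$. By Lemma \ref{weak} they satisfy $m(Q)\leq C/|Q|\leq2^{CJ}$. The same lemma shows that for any subfamily of these cubes, with union $F$,
\begin{equation}
\label{kolmogorov}
\sum|Q|\,m(Q)^{1/2}\leq\int_{F}(1+m_{W})^{1/2}\leq C|F|^{1/2}.
\end{equation}
The \emph{standard triple} of a cube $Q$ with center $c$ and diameter $\rho$ is $(c,\rho I,25m(Q)\rho^{2})$, and its associated set is $Q$. By \eqref{above} it has property (1), and its weight is at most $C|Q|m(Q)^{1/2}$. We sort the cubes into four types. The first three produce the bad triples.

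\textbf{Type 1: $m(Q)>D$, or $Q$ is not $\delta'$-flat}

These cubes have total measure at most $C/D$. We give them their standard triples. By \eqref{kolmogorov} the total weight is at most $CD^{-1/2}$, and we fix $D$ to make this at most $\eta/3$.

Each remaining cube comes with a convex quadratic polynomial $P$ such that $|W-P|\leq\delta'\rho^{2}$ on $B_{4\rho}(c)$. By \eqref{above}, its Hessian $M$ satisfies $0\leq M\leq CDI$.

\textbf{Type 2: $M$ has an eigenvalue smaller than $\lambda^{2}$}

Let $e$ be a corresponding unit eigenvector, and put
\[
T=\frac{\rho}{2}\big(e\otimes e+\lambda(I-e\otimes e)\big).
\]
Cover $Q$ by at most $C\lambda^{1-n}$ ellipsoids $c'+TB_{1}$ with $c'\in Q$. We have $c'+TB_{4}\subset B_{4\rho}(c)$, and $M[T\xi]\leq CD\lambda^{2}\rho^{2}$ for $\xi\in B_{4}$. So if $\delta'\leq\lambda^{2}$, the triples $(c',T,CD\lambda^{2}\rho^{2})$ have property (1) for a suitable $C$ and large $J$. Their associated sets are the ellipsoids themselves. Their weights add up to at most
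\[
C\lambda^{1-n}(\rho^{n}\lambda^{n-1})^{1-1/n}D^{1/2}\lambda\rho\leq CD^{1/2}\lambda^{1/n}|Q|.
\]
We fix $\lambda$ so that the total over all cubes of this type is at most $\eta/3$.

\textbf{Type 3: $M\geq\lambda^{2}I$, and $Q$ contains no $t$-point}

Suppose that $\delta'\leq c_{0}\lambda^{2}$ and $|p-DP(c)|\leq c_{0}\lambda^{2}\rho$, with $c_{0}>0$ small. Then $W(z)-p\cdot z$ is larger on the boundary of the inscribed ball of $Q$ than at its center, so $p\in\partial W(Q)$. Thus $|Q|\leq C\lambda^{-2n}|\partial W(Q)|$. The images of disjoint cubes under $\partial W$ overlap only in a null set, since $W^{*}$ is differentiable almost everywhere. By Lemma \ref{weak}, the cubes of this type have total measure at most $C\lambda^{-2n}/t$. We give them their standard triples, and use \eqref{kolmogorov} to fix $t$ so that the total weight is at most $\eta/3$.

\textbf{Type 4: $M\geq\lambda^{2}I$, and $Q$ contains a $t$-point}

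These cubes also receive their standard triples, which we label good. Property (2) now follows from \eqref{kolmogorov} and the choices above. It remains to check \eqref{blockgrowth} and \eqref{blockflat}.

Let $x\in Q\cap B_{1}$ and $p\in\partial W(x)$. For $|\xi|\leq\rho$ we have
\[
p\cdot\xi\leq W(x+\xi)-W(x)\leq DP(x)\cdot\xi+CD|\xi|^{2}+2\delta'\rho^{2}.
\]
Taking $|\xi|=\rho\sqrt{\delta'/D}$, we get $|p-DP(x)|\leq C\rho\sqrt{D\delta'}$. Hence for small $\delta'$,
\[
|W_{x,p}(\xi)-\tfrac12M[\xi]|\leq C\sqrt{D\delta'}\rho^{2}\leq\min\{\delta,\lambda^{2}/4\}\rho^{2}\quad\text{for }|\xi|\leq\rho.
\]
This proves \eqref{blockflat}. By convexity it also shows that $W_{x,p}(\xi)\geq\lambda^{2}\rho^{2}/4$ for $\rho\leq|\xi|\leq1$.

By \eqref{above}, an affine function that supports $W$ at a point of $Q$ differs from $\ell_{Q}$ by at most $CD\rho(\rho+|z-c|)$ at any point $z$. We apply this at $x$ and at the $t$-point of $Q$, and obtain
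\[
\frac{(|\xi|-\rho)^{2}}{4t}-CD\rho|\xi|\leq W_{x,p}(\xi)\leq CD|\xi|^{2}\quad\text{for }\rho\leq|\xi|\leq1.
\]
The left side is at least $|\xi|^{2}/(32t)$ when $|\xi|\geq CDt\rho$ for a suitable $C$. For smaller $|\xi|$ we use the lower bound $\lambda^{2}\rho^{2}/4$. This gives \eqref{blockgrowth}, and the rest of (3), with a constant $L_{1}$ that depends only on $n$, $D$, $\lambda$ and $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alexandrov}]
Let $\sigma\in(0,1/8)$ be a number depending only on $n$ and $\ep$, to be fixed at the end. Put $\eta=(4C_{*})^{-1/\sigma}$, let $L_{1}$ be given by Proposition \ref{cover}, and choose $J\geq J_{0}(n,\eta,\delta)$ with $L_{1}\leq2^{\sigma J}$. We prove the theorem with $\kappa=1/(6J)$. By a countable covering, it is enough to consider points of a ball $B_{r}(c)$ with $B_{4r}(c)\subset\subset B$.

\textbf{Step 1: The exceptional set}

We build a tree of triples $(c,T,h)$ for which $W(\xi)=h^{-1}U(c+T\xi)$ is normalized. The root is $(c,rI,h)$ with $h$ large, and we denote its weight by $\mu_{0}$. The children of $(c,T,h)$ are the triples $(c+Tc_{i},TT_{i},hh_{i})$ obtained by applying Proposition \ref{cover} to $W$. The step to a child is called good or bad according to its label. Since $U-\frac12|x|^{2}$ is convex, every triple in the tree satisfies
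\[
h^{-1}|T\xi|^{2}\leq W(\xi)+W(-\xi)-2W(0)\leq4\quad\text{for }\xi\in B_{4}.
\]
Hence $|T|^{2}\leq h$, and therefore $|\det T|\leq\mu(T,h)$.

Let $F_{m}$ be the union of the ellipsoids $c+TB_{1}$ over the triples of generation $m$ that are reached by at least $\sigma m$ bad steps. There are at most $2^{m}$ patterns of good and bad steps. So by property (2), these triples satisfy
\[
\sum|\det T|\leq\sum\mu(T,h)\leq\mu_{0}2^{m}C_{*}^{m}\eta^{\sigma m}=\mu_{0}2^{-m}.
\]
The semi-axes of each such ellipsoid are at least $s_{m}=2^{-3Jm}r$, so it can be covered by $C|\det T|s_{m}^{-n}$ balls of radius $s_{m}$. The Hausdorff content of $F_{m}$ is thus bounded by
\[
\cH^{n-\kappa}_{\infty}(F_{m})\leq C\mu_{0}2^{-m}s_{m}^{-\kappa}=C\mu_{0}r^{-\kappa}2^{-m/2}.
\]
This is summable in $m$. The set of points that lie in infinitely many $F_{m}$ therefore has zero content, and hence zero $\cH^{n-\kappa}$-measure.

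\textbf{Step 2: The choice of scale}

Let $x_{0}\in B_{r}(c)$ lie in only finitely many $F_{m}$, and let $y_{0}\in\partial U(x_{0})$. Starting from the root, we pass at each triple $(c,T,h)$ to a child whose set $Q_{i}$ contains $T^{-1}(x_{0}-c)$. This produces a branch $(c^{(m)},T^{(m)},h^{(m)})$ with $x_{0}\in c^{(m)}+T^{(m)}B_{1}$ for all $m$. The number $b(m)$ of bad steps among the first $m$ satisfies $b(m)<\sigma m$ for large $m$.

We select a generation as in the lemma of Pliss. Let $m_{1}$ maximize $b(m)-2\sigma m$ among all $m$ beyond an arbitrarily large threshold. Then $b(m_{1}+j)-b(m_{1})\leq2\sigma j$ for all $j\geq0$. Put $m_{0}=m_{1}+1$. The step leading to generation $m_{0}$ is good, and
\begin{equation}
\label{pliss}
b(m_{0}+j)-b(m_{0})\leq4\sigma j\quad\text{for all }j\geq0.
\end{equation}
Take $T=T^{(m_{0})}$ and $h=h^{(m_{0})}$, and define $\hat U$ by \eqref{uhat}, with $y_{0}$ in place of $DU(x_{0})$. Applying \eqref{blockflat} to the step leading to generation $m_{0}$, we get the second inequality in \eqref{goodsection}, with $L_{1}^{-2}I\leq M\leq L_{1}I$.

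\textbf{Step 3: Growth at all smaller scales}

By step $j$ we now mean the step from generation $m_{0}+j$ to generation $m_{0}+j+1$. Put $S_{j}=T^{-1}T^{(m_{0}+j)}$ and $k_{j}=h^{(m_{0}+j)}/h$. The function $k_{j}^{-1}\hat U(S_{j}\,\cdot)$ has the form $W_{x,p}$, where $W$ is the normalized function of generation $m_{0}+j$ and $x\in B_{1}$ lies in the set $Q_{i}$ chosen at step $j$.

Let $r_{j}$ be the product of the numbers $\rho_{i}$ over the good steps among $0,\dots,j-1$. By \eqref{pliss}, Proposition \ref{cover} and the inequality $L_{1}\leq2^{\sigma J}$, the singular values of $S_{j}/r_{j}$ and the number $k_{j}/r_{j}^{2}$ lie between $2^{-C\sigma Jj}$ and $2^{C\sigma Jj}$. Also $|S_{j}|\leq2^{-Jj}$. If $\sigma$ is small, it follows that $k_{j}\to0$. Hence $h^{(m)}\to0$, and $h$ can be made arbitrarily small in Step 2.

Fix $\xi$ with $0<|\xi|\leq1$. The numbers $t_{j}=|S_{j}^{-1}\xi|$ increase to infinity, so there is $j\geq0$ with $t_{j}\leq1<t_{j+1}$. For this $j$, write $a\approx a'$ if both $a/a'$ and $a'/a$ are at most $CL_{1}2^{C\sigma Jj}$. We claim that $\hat U(\xi)\approx k_{j}t_{j}^{2}$.

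If step $j$ is good, then $\rho_{i}<t_{j}\leq1$, and the claim is \eqref{blockgrowth}. Suppose that step $j$ is bad, and let $j'>j$ be the next good step. By \eqref{pliss} we have $j'-j\leq4\sigma j'$, so $1\leq j'-j\leq8\sigma j$. By property (1), both $k_{j'}/k_{j}$ and $t_{j}\in[2^{-3J},1]$ lie between $2^{-C\sigma Jj}$ and $2^{C\sigma Jj}$. A normalized function satisfies $W_{x,p}\leq C$ on $\overline B_{1}$, so $\hat U(\xi)\leq Ck_{j}$. On the other hand $t_{j'}>1$, so convexity and \eqref{blockgrowth} for step $j'$ give
\[
\hat U(\xi)\geq\hat U(\xi/t_{j'})\geq k_{j'}/L_{1}.
\]
This proves the claim.

By the bounds on $S_{j}/r_{j}$ and $k_{j}/r_{j}^{2}$, the claim implies $\hat U(\xi)\approx|\xi|^{2}$. Since $|\xi|\leq|S_{j}|\leq2^{-Jj}$, we have $2^{C\sigma Jj}\leq|\xi|^{-C\sigma}$. We fix $\sigma$ so small that $C\sigma\leq\ep$. Then the first part of \eqref{goodsection} holds with $L=CL_{1}^{2}$, which depends only on $n$ and $\ep$. In particular $U$ is differentiable at $x_{0}$, with $DU(x_{0})=y_{0}$.
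\end{proof}

\section{Upper bound for the singular set dimension}
We can now prove Theorem \ref{variable}. Theorem \ref{main} is the case $G=I$, $\psi=\Theta$ and $\gamma=1$.

Let $B$, $U$, $v$ and $Y$ be as in Section 2, and let $\ep$ be given by \eqref{exponents}. Apply Theorem \ref{alexandrov} to $U$ with $\ep/2$ in place of $\ep$. This determines $L=L(n,\gamma)$. The number $\delta$ will be chosen below in terms of $n$, $K$ and $\gamma$, and it determines $\kappa$. It suffices to show that every $x_{0}\in B$ with the properties listed in Theorem \ref{alexandrov} belongs to $\reg u$.

Let $y_{0}=DU(x_{0})$ and $d(y)=v(y)-v(y_{0})-x_{0}\cdot(y-y_{0})$. The function $d$ is convex and nonnegative, and its zero set is $\partial U(x_{0})=\{y_{0}\}$. Take $h$, $T$ and $M$ as in the theorem, and regard $U$ as $+\infty$ outside $\overline B$. By \eqref{legendre}, the Legendre transform of $\hat U$ is
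\[
V(\zeta)=\sup_{\xi}\big(\zeta\cdot\xi-\hat U(\xi)\big)=h^{-1}d\big(y_{0}+h(T^{\mathsf t})^{-1}\zeta\big).
\]
Let $|\zeta|\leq1/L$. By convexity $\hat U(\xi)\geq|\xi|/L$ for $|\xi|\geq1$, so the supremum may be restricted to $\overline B_{1}$. The maximum of $\zeta\cdot\xi-\frac12M[\xi]$ is also attained in $\overline B_{1}$. Thus \eqref{goodsection}, with $\ep/2$ in place of $\ep$, gives
\begin{equation}
\label{dual}
\frac{|\zeta|^{2+\ep}}{8L^{2}}\leq V(\zeta)\leq L|\zeta|^{2-\ep},\qquad\big|V(\zeta)-\tfrac12M^{-1}[\zeta]\big|\leq\delta.
\end{equation}
For the lower bound one takes $\xi$ in the direction of $\zeta$ with $|\xi|^{1-\ep/2}=|\zeta|/(2L)$. For the upper bound one notes that only those $\xi$ with $|\xi|^{1+\ep/2}\leq L|\zeta|$ contribute to the supremum.

Now put
\[
s=h^{1/2}(2L)^{-3/2},\qquad\tilde v(z)=s^{-2}d(y_{0}+sz),\qquad\|z\|=\frac{2Ls}{h}|T^{\mathsf t}z|.
\]
Since $U-\frac12|x|^{2}$ is convex, we have $\frac12|T\xi|^{2}\leq h\hat U(\xi)\leq hL$ for $|\xi|=1$. Hence $\|z\|\leq|z|$. Moreover $\tilde v\in\cV$, and $\tilde v(z)=(2L)^{3}V(\zeta)$, where $\zeta=sT^{\mathsf t}z/h$ has length $\|z\|/(2L)$. By \eqref{dual}, the function $\tilde v$ satisfies (G$_{0}$) with a constant $L'$ that depends only on $L$, and it is within $(2L)^{3}\delta$ of a quadratic polynomial on $E_{2}$. We choose
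\[
\delta=(2L)^{-3}\delta_{0}(n,\Lambda,\gamma,L').
\]
This is legitimate because $L$ does not depend on $\delta$.

It remains to check (A). By \eqref{dual}, the ellipsoid $y_{0}+sE_{1}$ lies in $\{d\leq Lh\}$, and these sets shrink to $y_{0}$ as $h\to0$. We may therefore take $h$ so small that $y_{0}+sE_{1}\subset Y$ and $C_{u}|sz|^{\gamma}\leq\|z\|^{\gamma}$ for all $z$. Lemma \ref{equation} then shows that $\tilde v$ satisfies (A) with $H=H_{y_{0}}$.

By Proposition \ref{epsreg}, $v$ has a second order expansion at $y_{0}$ with positive definite Hessian. By Lemma \ref{open}, $x_{0}=Dv(y_{0})\in\reg u$. So $\cH^{n-\kappa}(\sing u\cap B)=0$, and Theorem \ref{variable} follows by covering $\Omega$ with countably many such balls. \qed

\begin{rmk}
\label{cantor}
In Theorem \ref{variable} one must have $\kappa\leq\gamma$ when $\gamma<1$, even for convex $u$ and $G=I$. Let $Z\subset\RR$ be a self-similar Cantor set of dimension $d<1-\gamma$. Then $\dist(\cdot,Z)^{-\gamma}$ is locally integrable, so it is the second derivative of a convex $C^{1}$ function $f$. Put
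\[
u(x)=f(x_{1}),\qquad\psi(x)=\frac{\pi}{2}-\arctan\big(\dist(x_{1},Z)^{\gamma}\big).
\]
Then $\psi\in C^{0,\gamma}$, and $\tr\arctan D^{2}u=\psi$ holds classically where $x_{1}\notin Z$. Where $x_{1}\in Z$, no $C^{2}$ function touches $u$ from above. The Hessian of one that touches from below has at most one positive eigenvalue, so its phase is less than $\pi/2=\psi$. Thus $u$ is a viscosity solution. Its singular set $Z\times\RR^{n-1}$ has dimension $n-1+d$, which can be arbitrarily close to $n-\gamma$. When $\gamma=1$, the example $Z=\{0\}$, $f''=|x_{1}|^{-1/2}$ shows that $\kappa\leq1$, since its phase equals $\pi/2-\arctan(|\partial_{1}u|/2)$ if $f'(0)=0$.
\end{rmk}

\section{The case of the curvature equation}
We end by deducing Corollary \ref{curvature}. The shape operator of the graph of a $C^{2}$ function $u$ is
\[
(1+|Du|^{2})^{-1/2}(I+Du\otimes Du)^{-1}D^{2}u.
\]
It is similar to the symmetric matrix $G(Du)\,D^{2}u\,G(Du)$, where
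\[
G(p)=(1+|p|^{2})^{-1/4}(I+p\otimes p)^{-1/2}.
\]
So the special Lagrangian curvature equation is \eqref{general} with this $G$ and with $\psi=\Theta$. Under the hypotheses of the corollary every $p\in\partial u(x)$ satisfies $|p|\leq K$, and hence
\[
(1+K^{2})^{-1}I\leq G(p)\leq I.
\]
Theorem \ref{variable}, with $\gamma=1$ and with $1+K^{2}$ in place of $K$, gives $\cH^{n-\kappa}(\sing u)=0$. On $\reg u$ the function $u$ is a $C^{2}$ solution of a real analytic elliptic equation, so it is real analytic there. \qed

\end{document}
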